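\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand\dR{\mathbb R}
\newcommand\dC{\mathbb C}
\newcommand\dZ{\mathbb Z}
\newcommand\dN{\mathbb N}
\newcommand\dB{\mathbb B}
\newcommand\dD{\mathbb D}
\newcommand\cT{\mathcal T}
\newcommand\frh{\mathfrak h}
\newcommand\frd{\mathfrak d}
\newcommand\sfH{\mathsf H}
\newcommand\sfJ{\mathsf J}
\newcommand\sfm{\mathsf m}
\newcommand\sfd{\mathsf d}
\newcommand\sfq{\mathsf q}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathsf i}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\re{\mathrm{Re}\,}
\DeclareMathOperator\arcosh{arcosh}

\begin{document}
\title{\textbf{\Large Spectral design of plane domains and surfaces\\ with multiple eigenvalues}}
\author{Claude}
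\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite sequences, repetitions allowed, form the bottom of the Neumann spectrum of a smooth bounded plane domain. An eigenvalue with $p\ge1$ eigenvalues below it is known to have multiplicity at most $\max\{3,p+1\}$. We show that there is no further restriction, either on the multiplicities or on the values. The same holds for the Dirichlet spectrum up to an additive constant. We also prove that every conformal class on a closed surface contains a metric whose $k$-th positive eigenvalue has multiplicity $\lfloor (k-1)/2\rfloor$, $k\ge3$. Hence the maximal multiplicity for Laplace--Beltrami operators grows linearly in $k$. The proofs use resonators tuned to the desired eigenvalues, point interactions, and Brouwer's fixed point theorem.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
Colin de Verdi\`ere \cite{CdV87} proved that any finite part of the Laplace spectrum of a closed manifold of dimension at least three can be prescribed, together with its multiplicities. He also showed that every \emph{strictly} increasing finite sequence starting at zero is the bottom of the Neumann spectrum of a plane domain. In dimension two the topology of nodal sets restricts the multiplicities, and the following problem remained:
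\[
\begin{matrix}
\text{\emph{Which finite sequences, repetitions allowed,}}\\
\text{\emph{are the lowest eigenvalues of a plane domain?}}
\end{matrix}
\]

Our approach comes from the work of Holzmann and Lotoreichik on photonic crystals \cite{HL}. To each of finitely many prescribed frequencies they assign its own family of thin rods. When the spectral parameter is frozen at one of these frequencies, only the corresponding family resonates. Its rods then act as point interactions in the sense of \cite{AGHH}, and the problem is governed by a matrix of values of the Green function with an adjustable diagonal. In \cite{HL} this matrix is made invertible, which opens a gap. We make it \emph{vanish}, so that $m$ resonators produce an eigenvalue of multiplicity $m$. The difficulty is to cancel all $m(m-1)/2$ interactions in the plane while only about $m$ lower eigenvalues are available, and to do so at all frequencies at once.

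\subsection{Multiplicities of eigenvalues in two dimensions}
Consider an eigenvalue of multiplicity $m$ with $p\ge1$ eigenvalues strictly below it. Cheng \cite{Ch} bounded $m$ on a closed surface $\Sigma$ in terms of $p$ and the genus. Besson \cite{Be} and Nadirashvili \cite{Na} improved his bound to
\begin{equation}\label{eq:Besson}
m\le 2p+C(\Sigma).
\end{equation}
For Schr\"odinger operators on the sphere one has $m\le3$ if $p=1$, and $m\le 2p-1$ if $p\ge2$ \cite{HHN}. Similar estimates for plane domains are given in \cite{HMN,BH}; the latter work also surveys the subject.

The result closest to ours is the recent preprint of Chen, Long and Zhang \cite{CLZ}. They prove $m\le p+1$ for $p\ge3$ on the sphere, and they transfer any eigenvalue of a plane domain to the sphere without changing $p$ and $m$. Consequently
\begin{equation}\label{eq:CLZ}
m\le\max\{3,p+1\}
\end{equation}
holds for smooth Schr\"odinger operators on the sphere and for the Dirichlet and Neumann Laplacians on smooth bounded connected plane domains. They also show that their bound for plane domains is sharp. To our knowledge it was not known whether \eqref{eq:CLZ} can be attained by arbitrarily many consecutive eigenvalues of one domain, or whether the values can then be chosen freely.

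For Laplace--Beltrami operators on a fixed closed surface there are no holes and no potential at our disposal. Here the best lower bounds known to us are of order $\sqrt p$, as on the round sphere.

\subsection{Notations and statement of the main results}
A \emph{domain} is a bounded connected open subset of $\dR^2$ with $C^\infty$ boundary. We fix numbers and multiplicities
\[
0=a_0<a_1<\dots<a_n,\qquad m_0=1,\quad m_1,\dots,m_n\in\dN,
\]
and set $p_j:=\sum_{i<j}m_i$ and $N:=p_n+m_n$. An operator \emph{has the data} $(a_j,m_j)$ if its spectrum in $(-\infty,a_n]$ consists of the eigenvalues $a_j$, with multiplicities exactly $m_j$. The first main result is proved in Section~\ref{sec:graph}.

\begin{thm}\label{thm:domains}
The following statements are equivalent.
\begin{itemize}
\item[\rm(i)] $m_j\le\max\{3,p_j+1\}$ for $j=1,\dots,n$.
\item[\rm(ii)] The Neumann Laplacian of some domain has the data $(a_j,m_j)$.
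\item[\rm(iii)] For every sufficiently large $\Lambda$ the Dirichlet Laplacian of some domain has the data $(\Lambda+a_j,m_j)$.
\end{itemize}
\end{thm}

The necessity of (i) is the quoted bound \eqref{eq:CLZ}. Our contribution is its sufficiency, which does not rely on \cite{CLZ}. The second main result, proved in Section~\ref{sec:rods}, concerns the eigenvalues $0=\lambda_0<\lambda_1\le\dots$ of a closed surface.

\begin{thm}\label{thm:metrics}
Let $\Sigma$ be a closed connected surface, let $m\ge1$ and let $k\ge2m+1$. Every conformal class on $\Sigma$ contains a smooth metric with
\[
\lambda_{k-1}<\lambda_k=\dots=\lambda_{k+m-1}<\lambda_{k+m}.
\]
\end{thm}

Let us comment on these statements. Theorem~\ref{thm:domains} answers the question above completely for the Neumann problem, and it identifies all lists of multiplicities for the Dirichlet problem. The extremal list is
\[
1,\ 3,\ 5,\ 10,\ 20,\ 40,\ \dots
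\]
Thus, for $n\ge1$, the lowest $n+1$ distinct values can carry $5\cdot2^{n-1}-1$ eigenvalues and no more. Some shift in (iii) is unavoidable, because ratios of Dirichlet eigenvalues obey universal bounds. Our domains have many holes, and we make no claim about simply connected ones.

Theorem~\ref{thm:metrics} and \eqref{eq:Besson} show that the maximal multiplicity of $\lambda_k$ has exact order $k$ in every conformal class. We do not determine the best constant. On the sphere it lies between $1/2$ and $1$.

\subsubsection*{Organization of the paper}
Section~\ref{sec:stable} explains how exact multiplicities survive approximation. In Section~\ref{sec:graph} we realize the data on a planar graph and deduce Theorem~\ref{thm:domains}. Section~\ref{sec:rods} treats surfaces with thin rods. The passage from graphs to domains is carried out in Appendix~\ref{app}.

\section{Reduced forms and stable families}\label{sec:stable}

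All Hilbert spaces are real, and $\Sym_N$ denotes the symmetric $N\times N$ matrices with the operator norm. Let $Q$ be a bounded quadratic form on a Hilbert space $\mathcal D$. Let $\pi\colon\mathcal D\to\dR^N$ be bounded and onto, and assume that $Q$ is coercive on $\ker\pi$. The \emph{reduced form} is
\[
Q^\pi[f]:=\min\{Q[u]\colon \pi u=f\},\qquad f\in\dR^N.
\]
The minimizers form a $Q$-orthogonal complement of $\ker\pi$. Hence $Q$ and $Q^\pi$ have the same nullity and the same index (the maximal dimension of a negative subspace). For matrices, $Q^\pi$ is a Schur complement. If $\frh$ is a closed semibounded form with compact resolvent, the index of $\frh-a$ counts the eigenvalues below $a$, and its nullity is the multiplicity of $a$.

The next definition is a version of Colin de Verdi\`ere's weak transversality condition \cite{CdV88}. The strategy of passing from graphs to domains by means of such a condition is also his \cite{CdV87}.

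\begin{dfn}\label{def:model}
Let $\cT$ be a compact metric space. For $t\in\cT$ let $\frh_t$ be a closed semibounded form with compact resolvent, and let $\pi_t$ be a bounded map of its domain onto $\dR^N$, with $\frh_t[u]>a_n\|u\|^2$ on $\ker\pi_t\setminus\{0\}$. The family $(\frh_t,\pi_t)$ is \emph{stable} if the matrices $F^j_t:=(\frh_t-a_j)^{\pi_t}$ are continuous in $t$ and there is $\delta>0$ with the following property. Whenever $\widetilde F^j\colon\cT\to\Sym_N$ are continuous and uniformly $\delta$-close to $F^j$, there is one $t$ at which $\widetilde F^j_t$ has index $p_j$ and nullity $m_j$ for all $j=0,\dots,n$.
\end{dfn}

In particular, some member of a stable family has the data $(a_j,m_j)$.

\begin{lem}\label{lem:approx}
Let $(\frh_t,\pi_t)$ be stable. For small $h>0$ and $t\in\cT$ let $\frh^h_t$ be closed forms with compact resolvent and a common lower bound, and let $\pi^h_t$ be bounded maps into $\dR^N$. Assume that for all sequences $h\to0$, $t_h\to t$ the following holds.
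\begin{itemize}
\item[\rm(a)] If $\|u_h\|$ and $\frh^h_{t_h}[u_h]$ are bounded, then there is $u$ such that along a subsequence $\|u_h\|\to\|u\|$, $\pi^h_{t_h}u_h\to\pi_tu$ and $\liminf\frh^h_{t_h}[u_h]\ge\frh_t[u]$.
\item[\rm(b)] For every $u$ in the domain of $\frh_t$ there are $u_h$ with $\|u_h\|\to\|u\|$, $\pi^h_{t_h}u_h\to\pi_tu$ and $\frh^h_{t_h}[u_h]\to\frh_t[u]$.
\end{itemize}
Assume also that for fixed $h$ the form domains can be identified, locally in $t$, so that $\frh^h_t$, $\|\cdot\|^2$ and $\pi^h_t$ are norm continuous in $t$. Then $(\frh^h_t,\pi^h_t)$ is stable for all small $h$.
\end{lem}

\begin{proof}
There is $C$ such that for small $h$ and all $t$
\begin{equation}\label{eq:coercive}
C^{-1}\|u\|^2\le(\frh^h_t-a_n)[u]+C|\pi^h_tu|^2 .
\end{equation}
Otherwise (a) would produce a unit vector $u\in\ker\pi_t$ with $\frh_t[u]\le a_n$. By (b) the maps $\pi^h_t$ are onto for small $h$. So the reduced forms exist and are continuous in $t$.

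Fix $j$ and $t_h\to t$, and let $F_h$ be the reduced form of $\frh^h_{t_h}-a_j$. By \eqref{eq:coercive} and (a) we have $\liminf F_h[f_h]\ge F^j_t[f]$ whenever $f_h\to f$. Hence $F_h-F^j_t\ge-o(1)$. By (b) the values of $F_h-F^j_t$ tend to zero on $N$ vectors which converge to the standard basis. Therefore $F_h\to F^j_t$. The reduced forms thus converge uniformly on $\cT$, and the condition in Definition~\ref{def:model} is open.
\end{proof}

\section{Spectral analysis of resonators on a planar graph}\label{sec:graph}

Throughout this section we assume (i) of Theorem~\ref{thm:domains}. A \emph{Schr\"odinger matrix} on a finite simple graph is a symmetric matrix whose off-diagonal entries are negative on edges and zero elsewhere. The proof of the following theorem is technical and is given in Appendix~\ref{app}.

\begin{thm}\label{thm:transfer}
Let $\sfH_t$, $t\in\cT$, be a continuous family of Schr\"odinger matrices on a connected planar graph. Assume that it is stable, with $\pi$ the restriction to $N$ fixed vertices. Then {\rm(ii)} and {\rm(iii)} of Theorem~\ref{thm:domains} hold.
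\end{thm}

To construct such a family, we first design a chain whose attenuation can be adjusted independently at $a_0,\dots,a_n$.

\begin{lem}\label{lem:chain}
There are $\phi_0,\dots,\phi_n>0$ and $\eta\in(0,\frac12)$ with the following property. For $K\in\dN$ and $\nu\in[1-2\eta,1+2\eta]^{n+1}$ there is a tridiagonal matrix $\sfJ_K(\nu)\ge a_n+1$, continuous in $\nu$ and with entries $-1$ next to the diagonal, such that the upper right entry $\tau^j_K(\nu)$ of $(\sfJ_K(\nu)-a_j)^{-1}$ satisfies
\[
-\ln\tau^j_K(\nu)=K\phi_j\nu_j+O(1),\qquad j=0,\dots,n,
\]
uniformly in $K$ and $\nu$.
\end{lem}

\begin{proof}
For $b\in(a_n+3,\infty)^{n+1}$ put $\Phi_j(b):=\sum_{i=0}^n\arcosh\frac{b_i-a_j}2$. Then $\partial\Phi_j/\partial b_i=((b_i-a_j)^2-4)^{-1/2}$. The functions $x\mapsto((x-a_j)^2-4)^{-1/2}$ are linearly independent: in a nontrivial relation take the largest $j$ that occurs and continue analytically to $x\downarrow a_j+2$. Hence $\Phi$ is a local diffeomorphism at some point $b^*$. Set $\phi:=\Phi(b^*)$. For small $\eta$ there is a continuous $b(\nu)$ with $\Phi_j(b(\nu))=\phi_j\nu_j$.

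Let the diagonal of $\sfJ=\sfJ_K(\nu)$ consist of $K$ copies of $b_0(\nu)$, then $K$ copies of $b_1(\nu)$, and so on. Then
\[
1/\tau^j_K=\det(\sfJ-a_j)=\prod_l d_l,\qquad d_1=\sfJ_{11}-a_j,\quad d_l=\sfJ_{ll}-a_j-1/d_{l-1}.
\]
All $d_l$ are at least $2$. In the $i$-th block the recursion therefore contracts by a factor $1/4$ towards its fixed point $\exp\arcosh\frac{b_i-a_j}2$. Summing $\ln d_l$ gives the claim.
\end{proof}

Next we arrange the cancellation of interactions. Let $\Gamma$ be a graph with $N$ marked vertices, called \emph{resonators}, of which $m_j$ have \emph{level} $j$. Put $E(v):=a_j$ for a resonator of level $j$, and $E(v):=a_n+1$ for an unmarked vertex. A \emph{$j$-walk} is a walk with no interior vertex of level $j$.

Suppose that the edges have lengths $\ell^j_e>0$ and weights $w_e>0$. For distinct resonators $A,B$ of level $j$ let $D^j_{AB}$ be the least length of a $j$-walk from $A$ to $B$, and set
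\begin{equation}\label{eq:g}
g^j_{AB}(w):=\sum_{\gamma}\ \prod_{e\in\gamma}w_e\prod_{v\text{ interior to }\gamma}\frac1{E(v)-a_j},
\end{equation}
where $\gamma$ runs over the $j$-walks from $A$ to $B$ of length $D^j_{AB}$. A term changes sign exactly when the walk passes through a resonator of lower level.

\begin{prop}\label{prop:cancel}
There are a connected simple planar graph $\Gamma$ with resonators as above, numbers $\ell_e>0$, lengths $\ell^j_e\in[(1-\eta)\ell_e,(1+\eta)\ell_e]$ and $\rho>0$ with the following property. For each $j$ all $D^j_{AB}$ are finite, and there are positive weights $w^j(\xi)$, continuous in $\xi=(\xi_{AB})\in[-\rho,\rho]^{m_j(m_j-1)/2}$, such that
\[
g^j_{AB}(w^j(\xi))=\xi_{AB}\qquad\text{for all pairs $\{A,B\}$ of level $j$.}
\]
\end{prop}

\begin{proof}
Call level $j$ \emph{regular} if $m_j\le p_j+1$. By (i) the only possible exception is $j=1$ with $m_1=3$.

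\smallskip\noindent\emph{Step 1: the graph.}
We arrange the resonators in a row, one level after another. For a regular level $j$, insert its $m_j$ resonators into distinct ones among the $p_j+1$ gaps left by the lower levels, counting both ends. If $m_1=3$, begin instead with four resonators of levels $1,0,1,1$, in this order. In the final row, any two resonators of the same regular level are separated by one of lower level.

The vertices of $\Gamma$ are the points $(x,y)\in\dZ^2$ with $x+y$ even, $0\le x\le4N+4$ and $|y|\le2N$. We join $(x,y)$ to $(x+1,y\pm1)$ and to $(x+2,y)$. This is a piece of a triangular lattice. The $i$-th resonator of the row is placed at $(4i,0)$. For an edge $e$ whose ends have abscissae $x,x'$ we set $\ell_e:=|X(x)-X(x')|$, where $X$ is strictly increasing. If $m_1\le2$, take $X(x)=x$. If $m_1=3$, Step~3 will choose $X$ and add four edges. Step~2 applies regardless of these choices.

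\smallskip\noindent\emph{Step 2: a regular level $j$.}
Number the resonators of level $j$ from left to right, and let $x_A$ be their abscissae. For $A<m_j$ let $x'_A\in(x_A,x_{A+1})$ be the abscissa of the first resonator of lower level to the right of $A$. For $A<B$ consider the right isosceles triangle above the axis with hypotenuse $[x_A,x_B]$, and the one below the axis with hypotenuse $[x'_A,x_B]$. The \emph{cap} of such a triangle is the horizontal edge joining the two neighbours of its apex on its legs. Different triangles have different caps.

An edge is \emph{active} if it is a cap, lies on a leg of one of these triangles, or lies in one of the segments $[x_A,x'_A]$ of the axis. Put $\ell^j_e:=\ell_e$ for active edges and $\ell^j_e:=(1+\eta)\ell_e$ for all others. Give the upper and lower caps of the pair $A<B$ the weights $\alpha_{AB}$ and $\beta_{AB}$, and give every other edge weight $1$.

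Then $D^j_{AB}=X(x_B)-X(x_A)$, and the shortest $j$-walks are those which move to the right along active edges. Such a walk either stays above the axis, or follows the axis to $x'_A$ and then stays below it until $B$. Both $x+y$ and $x-y$ are nondecreasing along it. Hence it can use a cap of a pair $A'<B'$ only if $A\le A'<B'\le B$.

For the same reason, each of the two caps of the pair $A<B$ is used by exactly one shortest $j$-walk from $A$ to $B$, namely the one which follows the legs. The upper walk meets no resonator of lower level, and the lower walk meets exactly one. Therefore
\[
g^j_{AB}=\kappa_{AB}\,\alpha_{AB}-\kappa'_{AB}\,\beta_{AB}+R_{AB},\qquad \kappa_{AB},\kappa'_{AB}>0,
\]
where $R_{AB}$ is a polynomial in the cap weights of the pairs with $[A',B']\subsetneq[A,B]$. We solve $g^j_{AB}=\xi_{AB}$ for $\alpha_{AB}$ by induction on $B-A$. At each stage we first fix $\beta_{AB}$ so large that $\alpha_{AB}>0$ whenever all entries of $\xi$ lie in $[-1,1]$.

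\smallskip\noindent\emph{Step 3: level $1$ when $m_1=3$.}
Let $A,O,C,B$ be the resonators of levels $1,0,1,1$, from left to right. Split the vertices into four connected zones,
\[
Z_A=\{x<x_O\},\quad Z_O=\{x_O\le x\le x_O+1\},\quad Z_C=\{x_O+2\le x<x_B\},\quad Z_B=\{x\ge x_B\}.
\]
Let $X(x+1)-X(x)$ be equal to $1$ inside the zones, and to $L$, $L$, $L^2$ at the three successive borders. Here $L$ is large, and $O(1)$ refers to $L\to\infty$.

Let $e_A$ and $e_C$ be the horizontal edges leaving $O$ to the left and to the right. Add an edge $e_B$ from $(x_O,-2N)$ to $(x_B,-2N)$, drawn below the lattice. For distinct $P,Q\in\{A,B,C\}$ add an edge $f_{PQ}$ from $(x_P,2N)$ to $(x_Q,2N)$, drawn above the lattice. The graph remains planar. Put
\[
d_O:=0,\qquad d_A:=d_C:=L,\qquad d_B:=L^2+L.
\]
An edge between two zones $Z_P$, $Z_Q$ has $\ell_e=d_P+d_Q+O(1)$, except that edges between $Z_C$ and $Z_B$ have $\ell_e=L^2+O(1)$.

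Set $\ell^1_e:=\ell_e$ inside the zones and on $e_A,e_B,e_C$. Consider two types of walks from $P$ to $Q$: those whose only edge between zones is $f_{PQ}$, and those whose edges between zones are $e_P$ and $e_Q$. Choose the length of $f_{PQ}$ so that the least lengths of both types agree. This length is $d_P+d_Q+O(1)$, which is in the permitted range for large $L$. All remaining edges get $\ell^1_e:=(1+\eta)\ell_e$.

Now each of the six named edges has length $d_P+d_Q+O(1)$, where $Z_P,Z_Q$ are the zones it joins. Every other edge between zones exceeds the corresponding sum by at least $\eta L-O(1)$. Moreover, each additional visit to $Z_A$, $Z_B$ or $Z_C$ costs at least $2L-O(1)$. So for large $L$ the shortest $1$-walks are precisely the shortest walks of the two types. Those of the first type avoid $O$, and those of the second type pass through $O$ once. With all weights other than those of the $f_{PQ}$ equal to $1$, we get
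\[
g^1_{PQ}=\kappa_{PQ}\,w_{f_{PQ}}-\kappa'_{PQ},\qquad\kappa_{PQ},\kappa'_{PQ}>0 .
\]
Any positive $\rho\le1$ smaller than all three $\kappa'_{PQ}$ has the required property.
\end{proof}

We now replace the edges of $\Gamma$ by the chains from Lemma~\ref{lem:chain}. Let $T$ be large. The parameter $t=(\nu,\zeta)$ consists of a vector $\nu_e\in[1-2\eta,1+2\eta]^{n+1}$ for each edge and a number $\zeta_v\in[-1,1]$ for each resonator. We define $\sfH_t$ as follows.
\begin{itemize}
\item Each edge $e$ is subdivided, and its new vertices carry the matrix $\sfJ_{K_e}(\nu_e)$ with $K_e:=\lceil T\ell_e\rceil$.
\item The two ends of this chain are coupled to the ends of $e$ by the entry $-1/T$.
\item The diagonal entry is $E(v)+\zeta_v/T$ at a resonator, and $E(v)$ at an unmarked vertex of $\Gamma$.
\end{itemize}
These are Schr\"odinger matrices on a connected planar graph. Let $\pi$ be the restriction to the resonators.

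\begin{prop}\label{prop:stable}
For large $T$ the family $(\sfH_t,\pi)$ is stable.
\end{prop}

\begin{proof}
On $\ker\pi$ we have $\sfH_t\ge a_n+1-O(T^{-1})>a_n$. Eliminating the chains from $\sfH_t-a_j$ leaves a matrix $M^j$ on $\Gamma$. Its entry on an edge $e$ is $-c^j_e$, where
\begin{equation}\label{eq:c}
c^j_e:=T^{-2}\tau^j_{K_e}(\nu_e)\le T^{-2},\qquad -\ln c^j_e=T\ell_e\phi_j\nu_{e,j}+O(\ln T),
\end{equation}
and its diagonal entries are $M^j_{vv}=(\sfH_t)_{vv}-a_j+O(T^{-2})$.

The block of $F^j_t$ on the resonators of levels $i\ne j$ is $\mathrm{diag}(a_i-a_j)+o(1)$. It is thus invertible of index $p_j$. Let $S^j\in\Sym_{m_j}$ be its Schur complement. Equivalently, $S^j$ arises from $M^j$ by eliminating all vertices which are not of level $j$. The Neumann series gives
\begin{equation}\label{eq:S}
S^j_{AA}=\frac{\zeta_A}T+O(T^{-2}),\qquad
S^j_{AB}=-\sum_\gamma\ \prod_{e\in\gamma}c^j_e\prod_{v\text{ interior to }\gamma}\frac1{M^j_{vv}},
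\end{equation}
where $\gamma$ runs over all $j$-walks from $A$ to $B\ne A$.

Put $\eps_j:=e^{-T\phi_j}$, and introduce auxiliary variables $\xi^j_{AB}\in[-\rho,\rho]$. Suppose that
\begin{equation}\label{eq:match}
c^j_e=w^j_e(\xi^j)\,\eps_j^{\ell^j_e}\qquad\text{for all $e$ and $j$.}
\end{equation}
Only finitely many walks have length below a given bound, and the number of walks grows at most exponentially with the number of steps. Hence the shortest walks dominate in \eqref{eq:S}, and Proposition~\ref{prop:cancel} yields, uniformly in the parameters,
\begin{equation}\label{eq:Soff}
-\eps_j^{-D^j_{AB}}S^j_{AB}=\xi^j_{AB}+o(1),\qquad T\to\infty .
\end{equation}

Fix a large $T$, and let $\widetilde F^j$ be continuous and $\delta$-close to $F^j$. For small $\delta$ the block on the levels $i\neq j$ is still invertible of index $p_j$. Its Schur complement is $\widetilde S^j=S^j+O(\delta)$. Define a continuous map on the box of all $(\nu,\zeta,\xi)$ by
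\begin{align*}
\nu_{e,j}&\mapsto\nu_{e,j}+\frac{\ln c^j_e-\ln w^j_e(\xi^j)}{T\ell_e\phi_j}+\frac{\ell^j_e}{\ell_e},\\
\zeta_A&\mapsto\zeta_A-T\widetilde S^j_{AA}\qquad(A\text{ of level }j),\\
\xi^j_{AB}&\mapsto P_\rho\big(\xi^j_{AB}+\eps_j^{-D^j_{AB}}\widetilde S^j_{AB}\big),
\end{align*}
where $P_\rho$ is the nearest point projection of $\dR$ onto $[-\rho,\rho]$. By \eqref{eq:c} the first expression equals $\ell^j_e/\ell_e+o(1)$. By \eqref{eq:S} the second is $O(T^{-1})+O(T\delta)$. So the box is mapped into itself if $T$ is large and then $\delta$ is small.

Brouwer's theorem provides a fixed point. There the first line gives \eqref{eq:match}. By \eqref{eq:Soff} the argument of $P_\rho$ then lies in $(-\rho,\rho)$, again for large $T$ and sufficiently small $\delta$. The last two lines now say that $\widetilde S^j=0$. Hence $\widetilde F^j_t$ has index $p_j$ and nullity $m_j$ for every $j$.
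\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
Each of (ii) and (iii) implies (i) by \eqref{eq:CLZ}. Conversely, (i) implies (ii) and (iii) by Proposition~\ref{prop:stable} and Theorem~\ref{thm:transfer}.
\end{proof}

\section{Spectral analysis of surfaces with thin rods}\label{sec:rods}

In this section we prove Theorem~\ref{thm:metrics}. Fix a metric $g_0$ in the given class and put $\frd[u]:=\frac1{2\pi}\int_\Sigma|\nabla u|^2\,dA$. This form is conformally invariant. It suffices to find a smooth $w>0$ such that $\frd[u]-\int_\Sigma wu^2\,dA$ has index $k$ and nullity $m$. The metric $2\pi wg_0$ then has the required spectrum, with $\lambda_k=1$.

The conformal structure is fixed, so resonators cannot be insulated from each other as in Section~\ref{sec:graph}. Instead we group thin rods into triples which act as quadrupoles. We place the triples on a line and tilt them by $\pi/8$, which makes their leading interaction vanish; a similar effect for dipoles is known in physics as the magic angle. The remaining interaction is removed by a small background density. This density has to be nonnegative, which is the point of the next lemma.

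Let $\omega:=e^{\ii\pi/8}$, let $\dB$ be the closed unit ball of $\Sym_m$, and for distinct real $x_1,\dots,x_m$ put
\[
u_A(z):=\re\frac{\omega^2}{(z-x_A)^2},\qquad A=1,\dots,m.
\]
Integrals without a specified measure are taken with respect to area in $z$.

\begin{lem}\label{lem:V}
There are distinct $x_A\in(-1,1)$, a compact set $\mathcal K\subset\{|z|<1\}\setminus\{x_1,\dots,x_m\}$, positive numbers $\beta_0,\dots,\beta_m$, and smooth functions $V_t\ge0$ supported in $\mathcal K$ and affine in $t\in\dB$, such that
\[
\int V_t=\beta_0,\qquad\int V_tu_A=0,\qquad\int V_tu_Au_B=\beta_A\delta_{AB}-t_{AB}.
\]
\end{lem}

\begin{proof}
Start with any distinct real $x_A$. The functions $1$, $u_A$ and $u_Au_B$, $A\le B$, are linearly independent on every open set. Indeed, for a symmetric matrix $q$,
\[
\Delta\sum_{A,B}q_{AB}u_Au_B=8\sum_{A,B}q_{AB}(z-x_A)^{-3}(\bar z-x_B)^{-3}.
\]
If this vanishes on an open set, it vanishes with $z$ and $\bar z$ treated as independent variables, and so $q=0$. The harmonic functions $1,u_1,\dots,u_m$ are independent because of their poles.

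Let $E_r:=\{|z|<1/r,\ |z-x_A|>r\text{ for all }A\}$. We claim that, as $r\to0$,
\begin{equation}\label{eq:pv}
\int_{E_r}u_A\to0,\qquad\int_{E_r}u_Au_B\to0\quad(A\ne B).
\end{equation}
The first limit holds because $u_A$ has mean zero on circles about $x_A$ and is $O(|z|^{-2})$ at infinity. For the second, use $\omega^4=\ii$ to write
\[
2u_Au_B=\re\frac{\ii}{(z-x_A)^2(z-x_B)^2}-\re\,\partial_z\frac1{(z-x_A)(\bar z-x_B)^2}.
\]
The first term is odd under $z\mapsto\bar z$, so its integral is zero. By Stokes' theorem the second leads to $\oint_{\partial E_r}(z-x_A)^{-1}(\bar z-x_B)^{-2}\,d\bar z$. On the circle about $x_A$ the integrand contains only negative Fourier modes in the angle, and on the circle about $x_B$ only positive ones. These circles contribute nothing, and the others contribute $O(r)$. This proves \eqref{eq:pv}.

By \eqref{eq:pv} and linear independence, no nontrivial combination of the functions $u_A$ and $u_Au_B$, $A<B$, is nonnegative. Consider the vectors of their integrals against nonnegative $V\in C^\infty_c(\dC\setminus\{x_1,\dots,x_m\})$. These vectors form a convex cone contained in no closed half-space, so they fill the whole space. Take any such $V\not\equiv0$ and add a second one with the opposite vector. For the sum $V_*$ all these integrals vanish. They still vanish after a dilation which moves the $x_A$ and the support of $V_*$ into the unit disc.

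Choose a closed disc on which $V_*>0$. By linear independence there are smooth $\psi_t$ supported in it and linear in $t$, with $\int\psi_t=\int\psi_tu_A=0$ and $\int\psi_tu_Au_B=-t_{AB}$. Put $V_t:=CV_*+\psi_t$ with $C$ large.
\end{proof}

Next we introduce the rods. Let $y_1,\dots,y_M$ be distinct points of $\{|z|<1\}\setminus\mathcal K$. Let $G\in\Sym_M$ have the entries $G_{il}=-\ln|y_i-y_l|$ for $i\ne l$, and an arbitrary diagonal. For $c\in\dR^M$ put $u_c(z):=-\sum_ic_i\ln|z-y_i|$.

Take an isothermal coordinate $\zeta$ centred at a point of $\Sigma$, and set $z:=\zeta/\mu$ with $\mu>0$ small. Let $\sigma_0$ be normalized arc length on $|z|=1$. Let $\sigma_i$ be normalized area on the disc $|z-y_i|<r_i$, where
\[
\ln(1/r_i)+\tfrac14=\mu^{-1}+G_{ii}.
\]
For $s>0$ we consider on $H^1(\Sigma)$ the form
\[
Q_t[u]:=\frd[u]-\mu\sum_{i=1}^M\int u^2\,d\sigma_i-s\int V_tu^2 .
\]
The rods have density of order $(r_i^2|\ln r_i|)^{-1}$, which is the scaling used in \cite{HL}.

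\begin{lem}\label{lem:rods}
There are $C,s_0>0$, depending only on the family $V_t$, such that for $s<s_0$ and small $\mu$ the following holds. There is a bounded surjection $\pi\colon H^1(\Sigma)\to\dR\times\dR^M$, independent of $t$, on whose kernel $Q_t$ is coercive, and
\begin{equation}\label{eq:Qpi}
Q^\pi_t[b,c]=-c^\top Gc-2b\sum_ic_i-(1+\theta)\,s\int V_t(b+u_c)^2+O(\mu)(b^2+|c|^2)
\end{equation}
with $0\le\theta=\theta(t,b,c)\le Cs$. The term $O(\mu)$ is uniform in $t$ for fixed $y_i$, $G$ and $s$.
\end{lem}

\begin{proof}
Write $\bar u_i:=\int u\,d\sigma_i$. Let $U_c\in H^1(\Sigma)$ have $\sigma_0$-mean zero and solve $\frd(U_c,v)=\sum_ic_i(\bar v_i-\bar v_0)$ for all $v$. In the chart the Green function of $\frd$ is $-\ln|\zeta-\zeta'|$ plus a smooth function. Since the total charge is zero,
\[
U_c(z)=-\sum_ic_i\int\ln|z-z'|\,d\sigma_i(z')+O(\mu|c|),\qquad|z|\le1 .
\]
Thus $U_c=u_c+O(\mu|c|)$ on $\mathcal K$, and the oscillation of $U_c$ on each rod is $O(|c|)$. The logarithmic self-energy of $\sigma_i$ is $\ln(1/r_i)+\frac14$. So the means of $U_c$ over the rods form the vector $Zc$, where $Z=\mu^{-1}I+G+O(\mu)$.

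Define $\pi u=(b,c)$ by $b:=\bar u_0$ and $(Zc)_i=\bar u_i-b$. The form $Q^0[u]:=\frd[u]-\mu\sum_{i\ge1}\bar u_i^2$ equals $\frd$ on $\ker\pi$. Its minimizer for given $(b,c)$ is $U:=b+U_c$, and
\[
Q^0[U]=c^\top Zc-\mu\sum_i\big(b+(Zc)_i\big)^2=-c^\top Gc-2b\sum_ic_i+O(\mu)(b^2+|c|^2).
\]
The difference $B:=Q^0-Q_t$ is the nonnegative form
\[
B[u]=s\int V_tu^2+\mu\sum_i\int(u-\bar u_i)^2\,d\sigma_i .
\]
It satisfies $B[U]=s\int V_t(b+u_c)^2+O(\mu)(b^2+|c|^2)$. For $\mu\le s$, Poincar\'e's inequality on the unit disc and on the rods gives $B\le C's\,\frd$ on $\ker\pi$. If $C's\le\frac12$, then $Q_t$ is coercive there, and for $v\in\ker\pi$
\[
Q_t[U+v]-Q_t[U]\ge\tfrac12\frd[v]-2\big(C's\,\frd[v]\,B[U]\big)^{1/2}\ge-2C's\,B[U].
\]
Hence $Q_t[U]-2C'sB[U]\le Q^\pi_t[b,c]\le Q_t[U]$, which yields \eqref{eq:Qpi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metrics}]
For small $\eps>0$ put $L:=\ln(1/\eps)$ and $s:=L^{-1/2}$. For each $A$ place three rods at $x_A-\eps\omega$, $x_A$ and $x_A+\eps\omega$. Place $k-2m-1$ further rods at fixed distinct points outside $\mathcal K\cup\{x_1,\dots,x_m\}$, and give them the diagonal entries $G_{ii}=L$. Choose the diagonal on the $A$-th triple so that its block in $G$ is
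\[
L\begin{pmatrix}1&1&1\\1&1&1\\1&1&1\end{pmatrix}
+\ln2\begin{pmatrix}1&0&-1\\0&0&0\\-1&0&1\end{pmatrix}
-\frac{s\eps^4\beta_A}4\begin{pmatrix}0&0&0\\0&1&0\\0&0&0\end{pmatrix}.
\]
The off-diagonal entries here are indeed $-\ln\eps$ and $-\ln(2\eps)$.

Write the charges on the $A$-th triple as
\[
\sfm_A(0,1,0)+\sfd_A(-1,0,1)+\sfq_A(1,-2,1),
\]
and include the charges of the further rods in the vector $\sfm$. The three patterns are difference operators of orders $0,1,2$. For different triples, patterns of orders $l$ and $l'$ therefore interact at order $\eps^{l+l'}$. For $l=l'=2$, Taylor's formula and $\omega^4=\ii$ give the better estimate
\[
\eps^4\,\re\frac{6\omega^4}{(x_A-x_B)^4}+O(\eps^6)=O(\eps^6).
\]
Consequently
\begin{align*}
c^\top Gc={}&L|\sfm|^2+4\ln2\,|\sfd|^2-s\eps^4\sum_A\beta_A\sfq_A^2\\
&+O\big((|\sfm|+\eps|\sfd|)^2+(|\sfm|+\eps|\sfd|)\,\eps^2|\sfq|+\eps^6|\sfq|^2\big).
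\end{align*}
Likewise, uniformly on $\mathcal K$,
\[
u_c=\eps^2\sum_A\sfq_Au_A+O\big(|\sfm|+\eps|\sfd|+\eps^4|\sfq|\big).
\]

Pass to the coordinates
\[
\sfq':=\sqrt s\,\eps^2\sfq,\qquad b':=\sqrt{s\beta_0}\,b,\qquad\sfm':=\sqrt L\,\sfm,\qquad\sfd':=2\sqrt{\ln2}\,\sfd .
\]
As $\eps\to0$ we have $s\to0$, $sL\to\infty$ and $\eps^2/s\to0$. In the new coordinates the contributions of the errors above to \eqref{eq:Qpi} therefore tend to zero. So does the term $2b\sum c_i$, since $\sum c_i$ is the sum of the entries of $\sfm$. By Lemma~\ref{lem:V} the terms containing $\beta_A$, $A\ge1$, cancel. Thus the first three terms of \eqref{eq:Qpi} converge, uniformly in $t$ and on the unit sphere, to
\[
t[\sfq']-b'^2-|\sfm'|^2-|\sfd'|^2 .
\]
The number of negative squares is $1+(k-m-1)+m=k$.

Fix $\eps$ and then $\mu$ so that the matrix of $Q^\pi_t$ is within $1/4$ of $\mathrm{diag}(t,-I_k)$. Replace the bounded density $\mu\sum_{i\ge1}\sigma_i$ by a smooth, strictly positive density which is close to it in $L^2(\Sigma)$. Since $H^1(\Sigma)\subset L^4(\Sigma)$, this is a small perturbation of $Q_t$ in norm. We may thus assume that the new reduced matrix is
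\[
\begin{pmatrix}t+R_{11}&R_{12}\\R_{21}&-I_k+R_{22}\end{pmatrix},\qquad\|R(t)\|<\tfrac12,
\]
with $R$ continuous. The lower right block is negative definite, and its inverse has norm less than $2$. The Schur complement is therefore $t+\Psi(t)$ with $\|\Psi(t)\|<1$. It vanishes at a fixed point of $-\Psi\colon\dB\to\dB$. For this $t$ the form has index $k$ and nullity $m$, and its density is smooth and positive.
\end{proof}

\appendix
\section{Approximation of planar graphs by plane domains}\label{app}

We use the following known result on perforated domains. It is due to Cioranescu and Murat \cite{CM} for constant $W$. For the version below see \cite{DMa}, and see \cite{DMo} for the equivalence between convergence of solutions and of energies.

\begin{prop}\label{prop:holes}
Let $\dD$ be a disc and let $W\in C(\overline\dD)$ be positive. From every square $S$ of the grid $h\dZ^2$ with $\overline S\subset\dD$ remove the concentric closed disc of radius $\frac h2\exp(-2\pi/\int_SW)$. Call the resulting domain $\dD_h(W)$. As $h\to0$, the forms $\int|\nabla u|^2$ on $H^1_0(\dD_h(W))$ $\Gamma$-converge in $L^2(\dD)$ to $\int(|\nabla u|^2+Wu^2)$ on $H^1_0(\dD)$. That is, the limit form bounds the lower limit of the energies along every $L^2$-convergent sequence, and every $u\in H^1_0(\dD)$ is the limit of a sequence along which the energies converge to it.
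\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We apply Lemma~\ref{lem:approx} three times. In each case, for fixed $h$, the boundaries vary continuously with $t$ in $C^\infty$, and the coefficients vary continuously in the uniform norm. The maps $\pi^h_t$ are given by $L^2$-functions which are continuous in $t$. The continuity assumption of the lemma then follows by pulling back with diffeomorphisms close to the identity. It remains to check (a) and (b).

\smallskip\noindent\emph{Step 1: Neumann domains.}
Let $E_t$ be the lowest eigenvalue of $\sfH_t$ and let $\psi>0$ be its normalized eigenvector. Both are continuous in $t$ by the Perron--Frobenius theorem. For an edge $e=xy$ put $\gamma_e:=-(\sfH_t)_{xy}\psi_x\psi_y>0$. Then
\begin{equation}\label{eq:ground}
(\sfH_t-E_t)[\psi f]=\sum_{e=xy}\gamma_e(f_x-f_y)^2,\qquad\|\psi f\|^2=\sum_x\psi_x^2f_x^2 .
\end{equation}

By F\'ary's theorem the graph can be drawn with straight edges. Dilate the drawing so that the closed unit discs about the vertices are disjoint and meet only their own edges. Let $R_x$ be the disc of area $\psi_x^2$ about $x$, and let $L_e$ be the length of the part of $e$ outside these discs. Let $P_e$ be the rectangle with axis on $e$ and width $w_e:=h\gamma_eL_e$ which reaches a distance $3w_e$ into both discs. For small $h$ the rectangles are disjoint, and their end squares lie in the discs.

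We round the corners of the union of all $R_x$ and $P_e$. In coordinates $(\xi,\xi')$ along and across $e$, near a junction this union is $\{|\xi'|<\max(w_e/2,k(\xi))\}$, where $k\ge0$ is the half-width of the disc. Replace the maximum by $w_e\Theta(k/w_e)$. Here $\Theta$ is a fixed smooth function with $\Theta(r)=\frac12$ for $r\le\frac14$, $\Theta(r)=r$ for $r\ge1$, and $\max(\frac12,r)\le\Theta(r)\le1$ in between. This gives a domain $\Omega^h_t$. On $H^1(\Omega^h_t)$ put
\[
\frh^h_t[u]:=\int\big(h^{-1}|\nabla u|^2+E_tu^2\big),\qquad(\pi^h_tu)_x:=\psi_x^{-1}\int_{R_x}u,
\]
where $x$ runs over the $N$ distinguished vertices.

For (b), take $u_h$ equal to $f_x$ on $R_x$, affine in $\xi$ along the middle stretch of length $L_e$ of each $P_e$, and locally constant elsewhere. By \eqref{eq:ground} it recovers the vector $\psi f$.

For (a), suppose that $\|u_h\|\le C$ and $\int|\nabla u_h|^2\le Ch$, and let $f_x$ be the mean of $u_h$ on $R_x$. The Sobolev--Poincar\'e inequality gives $\|u_h-f_x\|_{L^8(R_x)}=O(h^{1/2})$. By H\"older's inequality the mean of $u_h$ over an end square in $R_x$ is $f_x+O(h^{1/4})$. The mean $\bar u(\xi)$ over the cross sections of $P_e$ satisfies $w_e\int|\bar u'|^2d\xi\le\int_{P_e}|\nabla u_h|^2$. Hence $\bar u$ is bounded, and
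\[
h^{-1}\int_{P_e}|\nabla u_h|^2\ge\gamma_e(f_x-f_y)^2-o(1).
\]
Poincar\'e's inequality across $e$ shows that the integral of $u_h^2$ outside the discs is $O(h)$. Passing to a subsequence along which $f$ converges, we obtain (a).

Fix a small $h$ and put $\Omega_t:=\sqrt h\,\Omega^h_t$. By scaling, the forms $\int_{\Omega_t}(|\nabla u|^2+E_tu^2)$ on $H^1(\Omega_t)$, with the rescaled maps $\pi_t$, are a stable family. One member has the data $(a_j,m_j)$. Its lowest eigenvalue is $E_t$, so $E_t=a_0=0$. This proves (ii).

\smallskip\noindent\emph{Step 2: potentials in a disc.}
Let $\dD$ be an open disc containing all $\overline{\Omega_t}$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$. With a new small parameter $h$ put $\chi_h:=\chi(\mathrm{dist}(\cdot,\Omega_t)/h)$ and $\varrho:=\chi_h+h$. In $L^2(\dD,\varrho\,dx)$ consider
\[
\frh^h_t[u]:=\int_\dD\Big(|\nabla u|^2+\big(E_t+h^{-1/2}(1-\chi_h)\big)u^2\Big)\varrho\,dx,\qquad u\in H^1_0(\dD),
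\]
and $\pi^h_tu:=\pi_t(u|_{\Omega_t})$. We call $\{0<\mathrm{dist}(\cdot,\Omega_t)<h\}$ the collar.

For (b), extend $u\in H^1(\Omega_t)$ to a fixed element of $H^1_0(\dD)$. By the trace theorem the integral of $u^2$ over the collar is $O(h)$. The term containing $h^{-1/2}$ is therefore $O(h^{1/2})$, and the other terms converge by dominated convergence.

For (a), bounded norm and energy imply that the weighted integral of $u_h^2$ beyond the collar is $O(h^{1/2})$. Since $\varrho$ decreases with the normal distance $r$ from the boundary,
\[
\varrho(r)u_h(r)^2\le4u_h(0)^2+2r\int_0^r\varrho\,|\partial_ru_h|^2 .
\]
Hence the weighted integral over the collar is $O(h)$. On $\Omega_{t_h}$ the sequence is bounded in $H^1$. After pulling back to $\Omega_t$, Rellich's theorem and lower semicontinuity give (a).

Fix a small $h$ and substitute $v=\sqrt\varrho\,u$. We obtain a stable family of forms $\int_\dD(|\nabla v|^2+W_tv^2)$ on $H^1_0(\dD)$ in $L^2(\dD)$, where
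\[
W_t:=\varrho^{-1/2}\Delta\varrho^{1/2}+E_t+h^{-1/2}(1-\chi_h)
\]
is continuous on $\cT\times\overline\dD$.

\smallskip\noindent\emph{Step 3: Dirichlet domains.}
Let $\Lambda$ be so large that $W_t+\Lambda>0$ for all $t$. With a new small parameter $h$ consider the forms $\int(|\nabla v|^2-\Lambda v^2)$ on $H^1_0(\dD_h(W_t+\Lambda))$, together with the maps from Step~2.

For a constant sequence $t_h=t$, conditions (a) and (b) follow from Proposition~\ref{prop:holes} and Rellich's theorem. If $t_h\to t$ and $\delta\in(0,1)$, then $W_{t_h}+\Lambda$ eventually lies between $(1-\delta)(W_t+\Lambda)$ and $(1+\delta)(W_t+\Lambda)$. The holes grow with the potential, so the three form domains are nested. Letting $\delta\to0$ gives (a), and a diagonal sequence gives (b).

The family is therefore stable for small $h$. For some $t$ the Dirichlet Laplacian on the domain $\dD_h(W_t+\Lambda)$ has the data $(\Lambda+a_j,m_j)$. This proves (iii).
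\end{proof}

\begin{thebibliography}{AGHH05}
\bibitem[AGHH05]{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn, and H.~Holden, \emph{Solvable Models in Quantum Mechanics}, 2nd ed., AMS Chelsea, 2005.
\bibitem[BH26]{BH} P.~B\'erard and B.~Helffer, Upper bounds on eigenvalue multiplicities for spheres and plane domains revisited, arXiv:2202.06587, final version 2026.
\bibitem[Be80]{Be} G.~Besson, Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes, \emph{Ann. Inst. Fourier} 30 (1980), 109--128.
\bibitem[CLZ26]{CLZ} Z.~Chen, C.-G.~Long, and S.~Zhang, Sharp universal bound on the multiplicity of Dirichlet, Neumann, and Robin eigenvalues on bounded plane domains, arXiv:2611.39408.
\bibitem[Ch76]{Ch} S.-Y.~Cheng, Eigenfunctions and nodal sets, \emph{Comment. Math. Helv.} 51 (1976), 43--55.
\bibitem[CM82]{CM} D.~Cioranescu and F.~Murat, Un terme \'etrange venu d'ailleurs, in \emph{Nonlinear Partial Differential Equations and Their Applications}, Coll\`ege de France Seminar, Vol.~II, Pitman, 1982.
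\bibitem[CdV87]{CdV87} Y.~Colin de Verdi\`ere, Construction de laplaciens dont une partie finie du spectre est donn\'ee, \emph{Ann. Sci. \'Ecole Norm. Sup.} 20 (1987), 599--615.
\bibitem[CdV88]{CdV88} Y.~Colin de Verdi\`ere, Sur une hypoth\`ese de transversalit\'e d'Arnold, \emph{Comment. Math. Helv.} 63 (1988), 184--193.
\bibitem[DMa95]{DMa} G.~Dal Maso and A.~Malusa, Approximation of relaxed Dirichlet problems by boundary value problems in perforated domains, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 125 (1995), 99--114.
\bibitem[DMo87]{DMo} G.~Dal Maso and U.~Mosco, Wiener's criterion and $\Gamma$-convergence, \emph{Appl. Math. Optim.} 15 (1987), 15--63.
\bibitem[HHN99]{HHN} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, and N.~Nadirashvili, On the multiplicity of eigenvalues of the Laplacian on surfaces, \emph{Ann. Global Anal. Geom.} 17 (1999), 43--48.
\bibitem[HMN99]{HMN} T.~Hoffmann-Ostenhof, P.~Michor, and N.~Nadirashvili, Bounds on the multiplicity of eigenvalues for fixed membranes, \emph{Geom. Funct. Anal.} 9 (1999), 1169--1188.
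\bibitem[HL17]{HL} M.~Holzmann and V.~Lotoreichik, Spectral analysis of photonic crystals made of thin rods, arXiv preprint, January 2017.
\bibitem[Na87]{Na} N.~Nadirashvili, Multiple eigenvalues of the Laplace operator, \emph{Mat. Sb.} 133 (1987), 223--237.
\end{thebibliography}
\end{document}
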